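# A Horn recursion for every representation of a reductive group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baldoni, Vergne and Walter described the moment cone of a quiver by a recursive, generally redundant, list of inequalities. We give a recursion for every representation of every connected reductive group, and for tensor cones in all Lie types. It uses only the signs of roots and weights, a dimension count and the Bruhat order. For a full-dimensional moment cone it yields the irredundant list. We also extend their recursion for Schubert positions of subrepresentations from quivers to arbitrary tensors. The same method proves saturation for flags of subrepresentations, and for Schubert coefficients under block inflation.

## 1. Results

Let $G$ be a connected complex reductive group, with maximal torus $T$, Borel subgroup $B=TN$, Weyl group $W$, and roots $R\supset R^+$. Let $\mathfrak a$ be the real span of the cocharacters of $T$, identified with its dual by a $W$-invariant inner product. Let $V$ be any finite-dimensional $G$-module, with multiset of weights $\Phi$. The cone $\operatorname{Cone}(G,V)$ is generated by the highest weights of $\mathbb C[V]$.

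For $H\in\mathfrak a$ and a $T$-module $M$, write $M(H<0)$ for the sum of the weight spaces that are negative on $H$, and similarly for other sign conditions. Put $V^H=V(H=0)$, and let $G^H$ be the centralizer of $H$.

### 1.1 Previous results

**Quivers.** The main theorem of Baldoni–Vergne–Walter [1, Theorem 4.3] has two parts. A counting recursion decides which Schubert varieties contain a subrepresentation of every representation of a quiver. The resulting inequalities, in general redundant, define the moment cone. Their sequel [2] allows cycles and reduces the number of tests; see also [5].

**General representations.** Ressayre [15] and Vergne–Walter [19] describe the inequalities by geometric conditions. Bulois–Denis–Ressayre [7], using a theorem of Paradan and Ressayre, compute the irredundant list by deciding whether certain morphisms are birational. Brion [6] characterizes the faces meeting the open Weyl chamber recursively, but this requires deciding whether smaller moment polytopes meet that chamber. None of these is a counting recursion like Horn's.

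**Tensor cones and Schubert calculus.** The Belkale–Kumar inequalities [3] are irredundant [15]. A cohomology-free recursion for them is known in types A, B and C [16]. Belkale and Kumar found necessary Horn-type conditions for nonvanishing of Schubert products on every $G/P$. Necessary and sufficient ones are known for cominuscule $G/P$ [14], and for their deformed product in several classical cases [4, 17].

### 1.2 The recursion

As in [1], set
$$e(H)=\#\{\alpha\in R^+:\alpha(H)<0\}-\#\{\phi\in\Phi:\phi(H)<0\}.$$

The *local pair* at $H$ is $(G^H,V^H)$. Its roots and weights are those vanishing on $H$. Call $H$ *trivial* if all roots and weights vanish on it.

Write $\tau\le H$ if $\tau$ is obtained from $H$ by a sequence of steps $\xi\mapsto s_\alpha\xi$ with $\alpha\in R^+$ and $\alpha(\xi)<0$. This is the Bruhat order on $WH$.

**Definition 1.** We define *rigid* and *hereditary* elements of $\mathfrak a$ by induction on $|R|+\dim V$.

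- $H$ is **rigid** if $e(H)=0$ and no $\tau<H$ is hereditary for the local pair at $H$.
- $H$ is **hereditary** if $e\ge0$ on $H$ and on everything reachable from $H$ by the following two moves.
  - *Specialization:* replace $\xi$ by any $\xi'$ with $\operatorname{sign}\chi(\xi')\in\{0,\operatorname{sign}\chi(\xi)\}$ for all $\chi\in R\cup\Phi$.
  - *Refinement:* replace a nontrivial $\xi$ by $\xi+\varepsilon\tau$. Here $\tau$ is rigid for the local pair at $\xi$, and $\varepsilon>0$ is so small that no nonzero sign changes.

Both clauses refer only to strictly smaller pairs. By induction, both notions depend only on the signs of the roots and weights on $H$. So this is a finite combinatorial recursion, with no determinants, cohomology or linear programming.

**Theorem A.** Let $(G,V)$ be arbitrary.

1. A dominant $\lambda$ lies in $\operatorname{Cone}(G,V)$ if and only if $(\lambda,H)\le0$ for all rigid $H$, and if and only if this holds for all hereditary $H$.
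2. Suppose the cone has nonempty interior. The outer normals of its facets meeting the open Weyl chamber are exactly the rigid $H\neq0$ with the following property: if $\tau$ and $-\tau$ are both hereditary for the local pair at $H$, then $\tau\in\mathbb RH$.

To apply part 2 to a quiver, first divide $G$ by the scalars that act trivially. We prove part 1 in a form that includes tensor cones. There the recursion produces exactly the Belkale–Kumar list, including in types D, E, F and G (Corollary 7).

The "Horn property" of [1] cannot be used for such an extension: Section 7 shows that it fails in general.

*Example.* Let $\mathrm{SL}_2^3\times\mathbb C^*$ act on $(\mathbb C^2)^{\otimes3}$, with weights $(\pm1,\pm1,\pm1;1)$. For $H=(-1,1,1;1)$ we have $e(H)=1-1=0$. The only $\tau<H$ is $(1,1,1;1)$. The local group is a torus, and $\tau$ is negative on the local weight $(-1,-1,-1;1)$. So $H$ is rigid. This gives the known three-qubit inequality $\lambda_2+\lambda_3\le\lambda_1+d$ in degree $d$.

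### 1.3 Subrepresentations

Call $H$ *dense* if $B\cdot V(H\ge0)$ is dense in $V$. For a quiver, and $H$ the indicator of a family of subsets, this is the $Q$-intersection condition of [1].

A *test* for $H$ is an element $\tau\in WH$ that is dense for the local pair at $H$. In particular $H$ itself is a test. Put
$$e(H,\tau)=\dim\mathfrak n(H<0,\tau<0)-\dim V(H<0,\tau<0).$$
Let $\kappa_H$ be the sum of the weights of $\mathfrak n(H<0)$ minus the sum of the weights of $V(H<0)$. Call $H$ *minuscule* if its eigenvalues on $\mathfrak g$ lie in $\{0,\pm1\}$ and its eigenvalues on $V$ are integers.

**Theorem B.** Let $(G,V)$ be arbitrary.

1. A minuscule $H$ is dense if and only if $e(H,\tau)\ge0$ for all tests $\tau$.
2. For any $H$, the map $\mathfrak n(H<0)\to V(H<0)$, $\xi\mapsto\xi v$, is bijective for general $v\in V^H$ if and only if $e(H)=0$, $\kappa_H(H)=0$, and $e(H,\tau)\ge0$ for all tests $\tau$.

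The tests of a minuscule element are minuscule for the local pair, so part 1 is a closed recursion. It applies to quivers and to arbitrary systems of tensors (Section 6.1). Part 2 characterizes the Ressayre elements of [1, 19] among admissible elements. It is a reduction to the Levi subgroup rather than a closed recursion.

For $w\in S_n$, let $w^{(m)}\in S_{mn}$ be obtained by replacing each 1 in the permutation matrix by an $m\times m$ identity block.

**Theorem C.** Let $m\ge1$.

1. A general representation of a quiver has a filtration with successive dimension vectors $d_1,\dots,d_k$ if and only if the same holds for $md_1,\dots,md_k$.
2. Schubert coefficients satisfy $c_{u,v}^w\ne0\iff c_{u^{(m)},v^{(m)}}^{w^{(m)}}\ne0$.
3. Deciding whether $c_{u,v}^w=0$, for permutations in one-line notation, is in $\mathsf{NP}\cap\mathsf{coNP}$.

For $k=2$, part 1 follows from Schofield's work [18]. For longer flags, Chern class and Ext criteria are given in [8]. For Grassmannian permutations, part 2 is equivalent to Knutson–Tao saturation [11]. Kirillov's proposed extension, which scales Lehmer codes, is false [12, 13]. Pak and Robichaux placed Schubert vanishing in $\mathsf{coRP}$ (see [12, §4.1]), so the new point in part 3 is membership in $\mathsf{NP}$.

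## 2. Positions

To treat tensor cones at the same time, fix $s\ge0$ and put $X=V\times\mathcal B^s$, where $\mathcal B$ is the variety of Borel subalgebras of $\mathfrak g$. Until Section 5 we assume $s\ge1$.

Let $E_\lambda$ be the irreducible module of highest weight $\lambda$. Let $\Gamma=\Gamma_s(G,V)$ be the cone generated by the dominant tuples $\lambda=(\lambda_1,\dots,\lambda_s)$ with
$$\operatorname{Hom}_G(E_{\lambda_1}\otimes\dots\otimes E_{\lambda_s},\mathbb C[V])\ne0.$$
It is rational polyhedral, by finite generation of invariants. For $s=1$ it is $\operatorname{Cone}(G,V)$, and for $V=0$ it is the tensor cone.

### Combinatorics

A *position* is a pair $p=(H,\mathbf b)$, where $H\in\mathfrak a$ and $\mathbf b=(b_1,\dots,b_s)$ is a tuple of $T$-fixed points of $\mathcal B$. Write $b_i=z_i\mathfrak b$ with $z_i\in W$, and put $H_i=z_i^{-1}H$. We call $(H_1,\dots,H_s)$ the *type* of $p$. Set
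$$\lambda(p)=\sum_i(\lambda_i,H_i),$$
$$e(p)=\dim\mathfrak g(H<0)-\dim V(H<0)-\sum_i\dim(\mathfrak g/b_i)(H<0).$$

Let $L=G^H$, with Weyl group $W_H$. A *local position* at $p$ is a position $q=(\tau,\mathbf b')$ with $b_i'\in W_Hb_i$ for all $i$. Intersection with $\mathfrak l$ identifies $Lb_i$ with the flag variety of $L$. So local positions can also be regarded as the positions of the local pair. We use the word "locally" for their properties in that role.

Write $q\prec p$ if $\tau\ne H$ and $\tau_i\le H_i$ for all $i$, the types being taken in $G$.

Definition 1 extends as follows.

- A position $p$ is *rigid* if $e(p)=0$ and no $q\prec p$ is locally hereditary.
- Specialization changes $H$ as before and keeps $\mathbf b$.
- Refinement sends $p$, with $H$ nontrivial, to $(H+\varepsilon\tau,\mathbf b')$, where $(\tau,\mathbf b')$ is locally rigid.
- A position is *hereditary* if $e\ge0$ on it and on every position reachable from it.

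Everything is $W$-equivariant. For $s=1$ we may therefore take $b_1=b_1'=\mathfrak b$, which recovers Section 1.

### Geometry

Let $P=P_H=LU$ be the parabolic subgroup with Lie algebra $\mathfrak p=\mathfrak g(H\ge0)$. Put
$$Y=Y_p=V(H\ge0)\times\prod_iPb_i,\qquad C=V^H\times\prod_iLb_i.$$
The map $\rho(y)=\lim_{t\to\infty}e^{-tH}y$ is a surjective morphism $Y\to C$. It satisfies $\rho(luy)=l\rho(y)$ for $l\in L$ and $u\in U$.

The variety $C$ plays the role of $X$ for the local pair. A local position $q=(\tau,\mathbf b')$ defines
$$Y^L_q=V^H(\tau\ge0)\times\prod_i(L\cap P_\tau)b_i'\subset C.$$

The map $\pi:G\times_P\overline Y\to X$ is proper, and its source has dimension $\dim X+e(p)$. Let $c(p)$ be the codimension of its image. By the fibre dimension theorem,
$$\text{every component of every fibre of }\pi\text{ has dimension at least }e(p)+c(p).\tag{1}$$

Call $p$ *dense* if $c(p)=0$. For $s=1$ this agrees with Section 1.3. For $V=0$ it means that the corresponding product of Schubert classes on $G/P$ is nonzero.

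**Lemma 2.** Let $p$ be dense. Then $e(p)\ge0$, and every specialization of $p$ is dense. If $q=(\tau,\mathbf b')$ is locally dense, then $(H+\varepsilon\tau,\mathbf b')$ is dense for small $\varepsilon>0$.

*Proof.* The first claim follows by comparing dimensions. Specialization enlarges both $P_H$ and $V(H\ge0)$, so it enlarges $Y$. Finally, $Y_{(H+\varepsilon\tau,\mathbf b')}=\rho^{-1}(Y_q^L)$, and the union of the $L$-translates of this set is dense in $Y$. ∎

The next lemma is the usual Hilbert–Mumford description.

**Lemma 3.** A dominant $\lambda$ lies in $\Gamma$ if and only if $\lambda(p)\le0$ for all dense $p$.

*Proof.* By Lemma 2, for each $\mathbf b$ the dense $H$ form a finite union of closed rational polyhedral cones. Both conditions thus define rational polyhedral cones, and we may assume $\lambda$ integral.

Let $A\subset\bigotimes E_{\lambda_i}$ be the closed cone of tensors $a=a_1\otimes\dots\otimes a_s$, where $a_i$ lies in the line stabilized by some $\beta_i\in\mathcal B$. The degree $k$ part of $\mathbb C[A]$ is $\bigotimes E_{k\lambda_i}^*$. So $\lambda\notin\Gamma$ exactly when all $G$-invariants on $V\times A$ of positive degree in $A$ are zero.

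If $a\ne0$ and $\beta_i\in P_Hb_i$ for all $i$, the least eigenvalue of $H$ occurring in $a$ is $\lambda(H,\mathbf b)$. Hence, if $\lambda(p)>0$, the flow $e^{-tH}$ drives every point lying over $Y_p$ into $V\times\{0\}$. If $p$ is dense, all those invariants are therefore zero.

Conversely, if they are zero, every orbit closure meets $V\times\{0\}$. By the Hilbert–Mumford–Kempf criterion [10], every point is then driven into $V\times\{0\}$ by a one-parameter subgroup. So the sets $GY_p$ with $\lambda(p)>0$ cover $X$. There are finitely many such sets, so one of them is dense. ∎

## 3. Proof of the recursion

**Lemma 4.** Suppose that $e(p)\ge0$ and that no $q\prec p$ is locally dense. Then $e(p)=0$ and $p$ is dense. Moreover, $G\times_PY\to X$ is an isomorphism over a $G$-stable open set $\Omega$ that meets $C$.

*Proof.* The fibre of $\pi$ over $x\in C$ is $F_x=\{gP:x\in g\overline Y\}$, and it contains $P$.

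Suppose it contains another point $awP$, with $a\in P$ and $w\in W$. Then $\tau=wH$ differs from $H$, and $a^{-1}x\in Y\cap w\overline Y$. The set $w\overline Y$ is closed and $T$-stable, so it contains $\rho(a^{-1}x)$. This point is $L$-conjugate to $x$. Thus $x\in L\cdot(C\cap w\overline Y)$.

Now
$$w\overline Y=V(\tau\ge0)\times\prod_i\overline{P_\tau wb_i}.$$
So $C\cap w\overline Y$ is the union of the sets $Y^L_q$ with $q=(\tau,\mathbf b')$ and $b_i'\in\overline{P_\tau wb_i}$ for all $i$. The pair $(P_\tau,wb_i)$ is $G$-conjugate to $(P_{H_i},\mathfrak b)$, and $(P_\tau,b_i')$ is $G$-conjugate to $(P_{\tau_i},\mathfrak b)$. By the closure relations of Schubert cells, the condition on $b_i'$ says that $\tau_i\le H_i$. Therefore
$$x\in\bigcup_{q\prec p}LY_q^L.$$

By hypothesis this finite union is not dense in $C$. Hence $F_x=\{P\}$ for general $x\in C$. Since $e(p)\ge0$, statement (1) gives $e(p)=c(p)=0$.

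For such $x$, the kernel of $d\pi$ at $[1,x]$ is identified with $\{\xi\in\mathfrak g(H<0):\xi x\in T_xY\}$. We have $T_xY=T_xX(H\ge0)$ and $\xi x\in T_xX(H<0)$. So an element $\xi$ of the kernel satisfies $\xi x=0$. Then $e^{t\xi}P\in F_x$ for all $t$, which forces $\xi=0$.

Thus the proper map $\pi$ is étale at the only point of its fibre over $x$. It is therefore an isomorphism over a neighbourhood of $x$. Remove from this neighbourhood the closed set $\pi(G\times_P(\overline Y\setminus Y))$, and let $\Omega$ be the union of the $G$-translates of what remains. ∎

For $G/B$, a related Bruhat-order condition appears in [9]. The next proof uses the optimal destabilizing direction of Kempf, Kirwan and Ness. The point is to optimize over the combinatorially defined set of hereditary positions.

**Theorem 5.** Every rigid position is dense, and every dense position is hereditary. For dominant $\lambda$, the following are equivalent:

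- $\lambda\in\Gamma$;
- $\lambda(p)\le0$ for all rigid $p$;
- $\lambda(p)\le0$ for all hereditary $p$.

*Proof.* We use induction on $|R|+\dim V$.

Let $p$ be rigid. If $H$ is trivial, then $Y=X$. Otherwise no $q\prec p$ is locally hereditary, so by induction none is locally dense. Lemma 4 then shows that $p$ is dense.

By induction, the local positions used in refinements are locally dense. So by Lemma 2, every position reachable from a dense position is dense and has $e\ge0$. Thus dense positions are hereditary.

In view of Lemma 3, it remains to prove that if $\lambda$ is positive on some hereditary position, then it is positive on some rigid position.

Hereditary positions are stable under specialization. So for each $\mathbf b$ they form a finite union of closed cones. Choose a hereditary $p=(H,\mathbf b)$ maximizing
$$f(p)=2\lambda(p)-|H|^2.\tag{2}$$
The maximum is positive. Optimality under rescaling of $H$ gives $\lambda(p)=|H|^2>0$. We claim that $p$ is rigid. This is clear if $H$ is trivial, so assume it is not.

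Let $\nu_i$ be the $L$-dominant $W_H$-conjugate of $z_i\lambda_i$, and then replace $\nu_1$ by $\nu_1-H$. Since $H$ is central in $\mathfrak l$, the tuple $\nu$ is $L$-dominant. Its pairing in $L$ with a local position $q=(\tau,\mathbf b')$ is
$$\nu(q)=\lambda(q)-(H,\tau).$$

If $q$ is locally rigid, then $(H+\varepsilon\tau,\mathbf b')$ is hereditary for small $\varepsilon>0$, and
$$f(H+\varepsilon\tau,\mathbf b')=f(p)+2\varepsilon\,\nu(q)-\varepsilon^2|\tau|^2.$$
Maximality gives $\nu(q)\le0$. By the induction hypothesis, it follows that $\nu(q)\le0$ for every locally hereditary $q$.

Now let $q\prec p$. Each $\tau_i-H_i$ is a nonnegative combination of positive coroots, so $\lambda(q)\ge\lambda(p)$. Also $|\tau|=|H|$ and $\tau\ne H$. Hence
$$\nu(q)\ge|H|^2-(H,\tau)>0.$$
So no $q\prec p$ is locally hereditary, and by induction none is locally dense. Since $p$ is hereditary, $e(p)\ge0$, and Lemma 4 gives $e(p)=0$. Thus $p$ is rigid. ∎

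Taking $s=1$ proves Theorem A(1).

## 4. The facets

**Lemma 6.** Suppose $\Gamma$ has nonempty interior. The outer normal $\mathbf n$ of any facet meeting the open chamber is the type of a rigid position.

*Proof.* Within the chamber, $\Gamma$ is cut out by finitely many hereditary positions, namely generators of the closed cones above. So $\mathbf n$ is the type of a hereditary position.

Take $\lambda'$ on the facet and in the open chamber. Then $\lambda=\lambda'+\varepsilon\mathbf n$ is dominant for small $\varepsilon>0$. On a hereditary position of type $\mathbf H$, the function (2) is at most
$$2\varepsilon(\mathbf n,\mathbf H)-|\mathbf H|^2/s,$$
with equality when $\mathbf H$ is a positive multiple of $\mathbf n$. So every maximizer has type $s\varepsilon\mathbf n$. Maximizers are rigid by the proof of Theorem 5, and rigidity is invariant under positive scaling. ∎

*Proof of Theorem A(2).* Let $s=1$.

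*Step 1. For every pair $(G,V)$, we have $\Gamma^\perp=\{\tau:\tau\text{ and }-\tau\text{ are hereditary}\}$.*

The inclusion $\supset$ follows from Theorem 5. For the converse, let $T_0\subset T$ be the subtorus corresponding to $\Gamma^\perp$. It acts trivially on $\mathbb C[V]^N$, and hence on the fraction field $\mathbb C(V)^N$. By Rosenlicht's theorem, rational invariants separate general orbits. So $T_0$ preserves $Nv$ for general $v$.

The stabilizer of such a $v$ in $T_0N$ surjects onto $T_0$, and therefore contains an $N$-conjugate of $T_0$. Thus $N\cdot V^{T_0}$ is dense in $V$. Every $\tau\in\Gamma^\perp$ is consequently dense, and so hereditary.

*Step 2. If $H$ is rigid, then $\Gamma\cap H^\perp$ and $\operatorname{Cone}(L,V^H)$ have the same linear span.*

We follow Ressayre's method of extending semi-invariants [15]. A nonzero $B$-semi-invariant polynomial is nonzero on $V(H\ge0)$, since $H$ is dense. If its weight lies in $H^\perp$, it is invariant under $e^{tH}$, so it is nonzero on $V^H$. Such weights generate the face $\Gamma\cap H^\perp$. This gives one inclusion.

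Conversely, let $h\in\mathbb C[V^H]$ be a nonzero $(B\cap L)$-semi-invariant of weight $\nu$. Restrict Lemma 4 to $V\times\{\mathfrak b\}$. It shows that
$$B\times_{B\cap P}V(H\ge0)\to V$$
is an isomorphism over a $B$-stable open set $\Omega_0$ meeting $V^H$.

The formula $[b,y]\mapsto\nu(b)^{-1}h(\rho(y))$ therefore defines a rational $B$-semi-invariant on $V$ of weight $\nu$. It is regular on $\Omega_0$ and equals $h$ on $\Omega_0\cap V^H$. Write it as $f_1/f_2$ in lowest terms. Then $f_1$ and $f_2$ are semi-invariants, and neither vanishes identically on $V^H$. Their weights lie in $\Gamma\cap H^\perp$, and $\nu$ is their difference.

*Step 3. Conclusion.* Apply Step 1 to the local pair. With Step 2, it shows that a rigid $H\neq0$ defines a facet exactly when it has the property stated in the theorem.

Such a facet is not contained in a chamber wall. Otherwise $H$ would be a negative multiple of a simple coroot $\alpha^\vee$. Then $s_\alpha H=-H<H$ would be locally trivial, hence locally hereditary, contradicting rigidity. Lemma 6 shows that every facet meeting the open chamber arises in this way. ∎

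**Corollary 7.** Let $G$ be semisimple, $V=0$ and $s=3$. The inequalities of the rigid positions with $P_H$ maximal are exactly the Belkale–Kumar inequalities.

*Proof.* The Belkale–Kumar list is indexed by maximal parabolics and Levi-movable triples of intersection number one [3]. By Lemma 4, rigid positions have both properties. Conversely, $\Gamma$ has nonempty interior, and each inequality on the list defines a facet meeting the open chamber [15]. Apply Lemma 6. ∎

## 5. Proof of Theorem B

Now allow $s\ge0$. Schofield's method [18] counts homomorphisms of general rank. We count pairs of points in a fibre of $\pi$ instead. Such pairs have finitely many relative positions, for every $G/P$.

For $y\in Y$, consider the map
$$\delta_y:\mathfrak g(H<0)\cong\mathfrak g/\mathfrak p\longrightarrow T_yX/T_yY,\qquad\xi\mapsto\xi y.$$
Its corank is $P$-invariant, and equals $c(p)$ for general $y$ by generic smoothness. Let $c_0(p)$ be its corank at a general point of $C$. For $s=1$ and $x=(v,\mathfrak b)\in C$, the map $\delta_x$ has the same kernel and cokernel as the map in Theorem B(2).

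A *test* for $p$ is a locally dense $q=(\tau,\mathbf b')$ with $\tau\in WH$. Define $e(p,q)$ by the formula for $e(p)$, with $\mathbf b'$ in place of $\mathbf b$ and the condition "$H<0$ and $\tau<0$" in place of "$H<0$". Define $\kappa(p)$ by the formula for $e(p)$, with the trace of $H$ in place of dimension.

**Proposition 8.** For every position $p$,
$$c(p)\ \le\ \max_{q\text{ a test}}\bigl(-e(p,q)\bigr)\ \le\ c_0(p).\tag{3}$$
If $s=0$, so that positions are just elements of $\mathfrak a$, then
$$c(H)=\max_\tau\bigl(\dim V(H<0,\tau<0)-\dim\mathfrak g(H<0,\tau<0)\bigr).\tag{4}$$
Here $\tau$ ranges over the elements of $WH$ for which $P\cdot V(H\ge0,\tau\ge0)$ is dense in $V(H\ge0)$.

*Proof.* For $\tau=wH$, put $P'=P_\tau$ and $Y'=wY$. For $y=(v,\beta_1,\dots,\beta_s)\in X$, set
$$n(y)=\dim V(H<0,\tau<0)+\sum_i\dim\mathfrak g/(\mathfrak p+\mathfrak p'+\beta_i).$$
This function is upper semicontinuous. It is unchanged when any $\beta_i$ is moved by $P\cap P'$. Hence
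$$n(y)\le n(\rho(y))\quad\text{for }y\in Y,\tag{5}$$
and for a local position $q=(\tau,\mathbf b')$,
$$n(x)-\dim\mathfrak g/(\mathfrak p+\mathfrak p')=-e(p,q)\quad\text{for }x\in Y_q^L.\tag{6}$$

*First inequality.* Let $\Sigma=\{(y,gP)\in Y\times G/P:y\in gY\}$. Each fibre of $\Sigma\to Y$ is a nonempty open subset of a fibre of $\pi$. By (1), it has dimension at least $e(p)+c(p)$.

The part of $\Sigma$ with $gP\in PwP/P$ is $P\times_{P\cap P'}(Y\cap Y')$. There are finitely many such parts. So for some $w$ and some irreducible component $D$ of $Y\cap Y'$, the set $PD$ is dense in $Y$ and
$$\dim\mathfrak p/(\mathfrak p\cap\mathfrak p')+\dim D\ \ge\ \dim Y+e(p)+c(p).$$

For $y\in D$, the space $T_yY+T_yY'$ has codimension $n(y)$ in $T_yX$. Thus
$$\dim D\le\dim(T_yY\cap T_yY')=2\dim Y-\dim X+n(y).$$
Also $e(p)=\dim\mathfrak g/\mathfrak p+\dim Y-\dim X$ and $\dim\mathfrak p=\dim\mathfrak p'$. Combining these facts gives
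$$c(p)\le n(y)-\dim\mathfrak g/(\mathfrak p+\mathfrak p')\qquad\text{for all }y\in D.\tag{7}$$

The set $\rho(D)$ lies in $V^H(\tau\ge0)\times\prod Lb_i$, which is a finite union of locally closed sets $Y^L_q$. So $\rho$ maps a dense open subset of $D$ into one $Y_q^L$. Since $PD$ is dense in $Y$, the set $LY_q^L$ is dense in $C$. Thus $q$ is a test, and (5)–(7) give $c(p)\le-e(p,q)$.

*Second inequality.* Let $q$ be a test. Since $LY_q^L$ is dense in $C$, the corank $c_0(p)$ is attained at some $x=(v,\beta_1,\dots,\beta_s)\in Y_q^L$. Compose $\delta_x$ with the projection onto
$$V(H<0,\tau<0)\oplus\bigoplus_i\mathfrak g/(\mathfrak p+\mathfrak p'+\beta_i).$$
As $v\in V(\tau\ge0)$, the composite factors through $\mathfrak g/(\mathfrak p+\mathfrak p')$. By (6), $c_0(p)\ge-e(p,q)$.

*The case $s=0$.* Here $D=V(H\ge0,\tau\ge0)$, so (7) gives "$\le$" in (4). For any $\tau$ allowed in (4), the corank $c(H)$ is attained at a point of $V(H\ge0,\tau\ge0)$. The factorization just used gives "$\ge$". ∎

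The following theorem contains Theorem B as the case $s=1$.

**Theorem 9.**

1. If $H$ is minuscule, both inequalities in (3) are equalities. In particular, $p$ is dense if and only if $e(p,q)\ge0$ for all tests $q$.
2. For any $p$, the map $\delta_x$ is bijective for general $x\in C$ if and only if $e(p)=\kappa(p)=0$ and $e(p,q)\ge0$ for all tests $q$.

*Proof.* Write $y=(v,u_1\beta_1,\dots,u_s\beta_s)\in Y$ with $u_i\in U$ and $\beta_i\in Lb_i$, and put $x=\rho(y)$. Identify $\mathfrak g/(\mathfrak p+u_i\beta_i)$ with $\mathfrak g/(\mathfrak p+\beta_i)$ by $\operatorname{Ad}u_i^{-1}$. Then $\delta_y$ and $\delta_x$ have the same $H$-graded target, and
$$\delta_y(\xi)=\bigl(\xi v,\operatorname{Ad}(u_1^{-1})\xi,\dots,\operatorname{Ad}(u_s^{-1})\xi\bigr).$$
So $\delta_x$ commutes with $H$, and $\delta_y-\delta_x$ strictly raises eigenvalues of $H$.

If $H$ is minuscule, the source has only the eigenvalue $-1$, and all eigenvalues of the target are at most $-1$. Hence $\delta_y=\delta_x$ and $c(p)=c_0(p)$. This proves part 1.

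In part 2, necessity follows from the equivariance of $\delta_x$ and from (3). For sufficiency, (3) gives $c(p)=0$. Since $e(p)=0$, the map $\delta_y$ is bijective for general $y$. We conclude by the determinant argument of Belkale and Kumar [3]. The maps $e^{-tH}\delta_ye^{tH}$ tend to $\delta_x$ as $t\to\infty$, and their determinant is $e^{t\kappa(p)}\det\delta_y=\det\delta_y$. So $\det\delta_x\ne0$. ∎

For $V=0$, part 1 is a recursion of the kind proved in [14]. Part 2 is then a necessary and sufficient Horn-type criterion for Levi-movability on every $G/P$.

## 6. Applications

### 6.1 Systems of tensors

Let $(E_x)$ be a finite family of vector spaces with ordered bases. Let $V=\bigoplus_aV_a$, where each $V_a$ is a $\prod\mathrm{GL}(E_x)$-submodule of some
$$\operatorname{Hom}(E_{x_1}\otimes\dots\otimes E_{x_k},\,E_{y_1}\otimes\dots\otimes E_{y_l}).$$
Call a family of subspaces $S_x\subset E_x$ a *subrepresentation* of $v\in V$ if each $v_a$ induces the zero map $\bigotimes S_{x_i}\to\bigotimes E_{y_j}/S_{y_j}$. This covers quivers ($k=l=1$), subalgebras ($k=2$, $l=1$), and isotropic subspaces of forms of any degree ($l=0$).

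Enlarge the group by a factor $\mathbb C^*$ scaling each $V_a$. Given coordinate subspaces $S_x$, let $H$ be $1$ on the basis vectors in $S_x$, $0$ on the other basis vectors, and $k-1$ on the factor scaling $V_a$. Then $H$ is minuscule, and $V(H\ge0)$ consists of the $v$ having $(S_x)$ as a subrepresentation.

By properness, $H$ is dense exactly when every $v$ has a subrepresentation in the Schubert variety of $(S_x)$. Theorem B(1) decides this recursively. This extends part (1) of the main theorem of [1] to all systems of tensors.

### 6.2 Proof of Theorem C

*Part 1.* Take $s=0$, and let $V$ be the representation space of the quiver in dimension $\sum d_j$. Let $H$ have decreasing eigenvalues with multiplicity vectors $d_1,\dots,d_k$. Then $G\cdot V(H\ge0)$ is the set of representations admitting the required filtration.

Tensor the space at each vertex with $\mathbb C^m$. This replaces $\mathfrak g$ and $V$ by $\mathfrak g\otimes\mathrm{Mat}_m$ and $V\otimes\mathrm{Mat}_m$. The map $\xi\mapsto\xi(y\otimes1)$ is the tensor product of $\xi\mapsto\xi y$ with the identity of $\mathrm{Mat}_m$. Comparing coranks gives $c(H\otimes1)\le m^2c(H)$.

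Choose $\tau$ attaining the maximum in (4). By generic smoothness, the density condition in (4) is equivalent to the following:
$$\mathfrak p\to V(H\ge0)/V(H\ge0,\tau\ge0),\quad\xi\mapsto\xi y,\quad\text{is onto for some }y\in V(H\ge0,\tau\ge0).\tag{8}$$
Condition (8) is preserved by tensoring. So $\tau\otimes1$ is allowed in (4) for $H\otimes1$, and both dimensions in (4) are multiplied by $m^2$. Therefore
$$c(H\otimes1)=m^2c(H),$$
which proves part 1.

*Part 2.* Put $r_w(i,j)=\#\{k\le i:w(k)>n-j\}$. Let $\mathrm{Fl}$ be the variety of flags $(E_i)$ in $\mathbb C^{mn}$ with $\dim E_i=mi$. Both $w^{(m)}$ and its inverse have descents only at multiples of $m$. So the Schubert class $\sigma_{w^{(m)}}$ is the pullback from $\mathrm{Fl}$ of the class of
$$\{(E_i):\dim(E_i\cap F_j)\ge m\,r_w(i,j)\text{ for all }i,j\},$$
where $(F_j)\in\mathrm{Fl}$ is fixed. Pullback is injective on cohomology.

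Given $w_1,w_2,w_3\in S_n$, take the star quiver with three inward arms. Put dimension $mn$ at the centre and dimensions $m,2m,\dots,(n-1)m$ along each arm. A general representation amounts to three general flags $F^1,F^2,F^3\in\mathrm{Fl}$.

Consider chains of subrepresentations whose $i$th term has dimension $mi$ at the centre and dimension $m\,r_{w_t}(i,j)$ at vertex $j$ of arm $t$. Such a chain gives a common point of the three Schubert varieties.

Conversely, suppose these varieties meet. By Kleiman transversality they then meet in their open cells, where all the rank inequalities are equalities. At such a point, the spaces $E_i\cap F_j^t$ form a chain of the required kind.

So a general representation has such a chain exactly when $\prod_t\sigma_{w_t^{(m)}}\ne0$. By part 1, this condition does not depend on $m$.

Finally, $\ell(w^{(m)})=m^2\ell(w)$, and the class dual to $\sigma_{w^{(m)}}$ on $\mathrm{Fl}$ is $\sigma_{(w_0w)^{(m)}}$. If $\ell(u)+\ell(v)\ne\ell(w)$, both coefficients vanish. Otherwise take $(w_1,w_2,w_3)=(u,v,w_0w)$.

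*Part 3.* Check the length condition, and use the star quiver with $m=1$. Then $\dim V$ and $\dim\mathfrak g$ are polynomial in $n$.

Nonvanishing is certified by a point $y$ at which $\delta_y$ is onto. Vanishing is certified by a $\tau\in WH$ giving a positive value in (4), together with a point $y$ satisfying (8).

In each case $y$ need only avoid the zeros of a nonzero minor of degree at most $\dim V$. So $y$ can be chosen with coordinates in $\{0,\dots,\dim V\}$. The ranks can be checked in polynomial time. ∎

## 7. The Horn property of [1] fails in general

In [1], $H$ is a *Horn element* if $H^\perp$ is spanned by weights, $e(H)=0$, and $\kappa_H\in\operatorname{Cone}(G^H,V^H)$. The *Horn property* says that the inequalities of the Horn elements define the cone.

Let $G=\mathrm{GL}_3\times\mathbb C^*$, with basic characters $\epsilon_1,\epsilon_2,\epsilon_3,\psi$ of $T$. Take
$$V=S^3\mathbb C^3\oplus\mathbb C_\psi\oplus\mathbb C_\chi,\qquad\chi=2\psi-\epsilon_1-\epsilon_2-\epsilon_3.$$
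The element $(tI,t^3)$ acts by $t^3$, so the action contains the homotheties and meets the hypothesis of [1].

Let $H=(-2,1,4;0)$. All three positive roots are negative on $H$, so $G^H=T$. The weights negative on $H$ are $3\epsilon_1$, $2\epsilon_1+\epsilon_2$ and $\chi$. Hence $e(H)=0$.

The weights vanishing on $H$ are $2\epsilon_1+\epsilon_3$, $\epsilon_1+2\epsilon_2$ and $\psi$. They span $H^\perp$, and their negatives generate $\operatorname{Cone}(T,V^H)$. This cone contains
$$\kappa_H=(2\epsilon_1-2\epsilon_3)-(5\epsilon_1+\epsilon_2+\chi)=-(2\epsilon_1+\epsilon_3)-2\psi.$$

So $H$ is a Horn element. But the coordinate function on $\mathbb C_\chi$ is a semi-invariant of weight $-\chi$, and $(-\chi,H)=3>0$. The inequality given by $H$ is therefore false.
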